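# The 1/d expansion of the critical temperature of the Ising and O(N) models is asymptotic to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fisher and Gaunt (1964) derived a formal expansion of the critical temperature of the Ising model on $\mathbb Z^d$ in powers of $1/d$. Gerber and Fisher (1974) extended it to the $O(N)$ models. We prove that these expansions are asymptotic to all orders, for every $N\ge1$. We use no Griffiths-type inequality, so the result covers the classical Heisenberg model. It also shows that the thresholds for exponential decay and for long-range order differ by less than any power of $1/d$.

## 1. Introduction

### 1.1 The problem

Fix $N\ge1$. Spins take values in $S=\{u\in\mathbb R^N:|u|^2=N\}$, with uniform probability measure $du$. Put
$$s=\frac1{2d},\qquad \beta=bs .$$
On the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, with $L$ even, the $O(N)$ model in the field $\eta$ has density proportional to
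$$\exp\Big(\beta\sum_{\text{edges }xy}\sigma_x\cdot\sigma_y+\sum_x\eta_x\cdot\sigma_x\Big).$$
The cases $N=1,2,3$ are the Ising, XY and Heisenberg models.

Let $\mathbf e$ be the first unit vector of $\mathbb R^N$. For $\eta\equiv t\mathbf e$, write $\langle\cdot\rangle_{b,t}$ for the expectation and $p_L(b,t)$ for the logarithm of the partition function per site. Set
$$p=\lim_Lp_L,\qquad \bar\sigma=L^{-d}\sum_x\sigma_x,\qquad \chi_L(b)=\sum_x\langle\sigma_0^1\sigma_x^1\rangle_{b,0}.$$

Call $b$ *disordered* if the spontaneous magnetisation $\partial_tp(b,0+)$ vanishes and $\langle\sigma_0\cdot\sigma_x\rangle_{b,0}$ decays exponentially, uniformly in large $L$. Call $b$ *ordered* if $\liminf_L\langle|\bar\sigma|^2\rangle_{b,0}>0$. Define
$$b_-=\sup\{b:\text{all of }[0,b]\text{ is disordered}\},\qquad b_+=\inf\{b:\text{all of }[b,\infty)\text{ is ordered}\}.$$
Then $b_-\le 2d\beta_c\le b_+$, whether $\beta_c$ is defined by the susceptibility, the spontaneous magnetisation or long-range order. For $N\ge3$ it is, to my knowledge, open whether $b_-=b_+$.

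As $L\to\infty$, each Taylor coefficient of $1/\chi_L(b)$ stabilises to a polynomial in $s$. Collecting powers of $s$ gives a formal series
$$\sum_{j\ge0}P_j(b)s^j,\qquad P_j\in\mathbb Q[b],\quad P_0=1-b \tag{1}$$
(see Section 7). It has a unique formal root $b=\sum_ja_js^j$, with $a_j=a_j(N)\in\mathbb Q$. This root is the formal $1/d$ expansion of the critical point.

Fisher and Gaunt [FG] computed it to fifth order for $N=1$, and Gerber and Fisher [GF] did so for general $N$. Butera and Pernici, who extended the Ising series, described its status as follows [BP, §IV]: "All these expansions are presumably of asymptotic character, but so far this property has been established only in the case of the spherical model".

### 1.2 Previous rigorous results

* For all $N$, the infrared bound of Fröhlich, Simon and Spencer [FSS] gives $b_+\le1+s+3s^2+O(s^3)$.
* For $N=1$, Fisher's comparison with self-avoiding walk [F] and the expansion of the connective constant [HS] give $2d\beta_c\ge1+s+\frac73s^2+7s^3+O(s^4)$. With [FSS], this gives $2d\beta_c=1+s+O(s^2)$.
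* Qiu [Q] recently sharpened both Ising bounds for $d=3$. Carried over to general $d$, Qiu's infrared bound would appear to fix one more coefficient.
* For $N\ge2$, Simon [S1] proved that there is no spontaneous magnetisation for $b<1$; see also [AS, BFS]. I know of no result determining even the coefficient of $s$.
* Biskup and Chayes [BC] compare such models with mean-field theory, with free-energy errors $O(1/d)$.
* Expansions to all orders are known for self-avoiding walk [HS], percolation [HoS] and the spherical model [GF].

### 1.3 Results

**Theorem 1.** *For every $N\ge1$ and $k\ge1$, as $d\to\infty$,*
$$b_-=\sum_{j<k}a_js^j+O(s^k),\qquad b_+=\sum_{j<k}a_js^j+O(s^k).$$
*In particular, $b_+-b_-=O(d^{-k})$ for every $k$. With $\kappa=N/(N+2)$,*
$$b_\pm=1+s+(2+\kappa)s^2+6(1+\kappa)s^3+O(s^4). \tag{2}$$

We derive (2) below. Further coefficients can be taken from the published finite enumerations, which I have not repeated. For the Ising model, [FG, BP] give
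$$\frac1{2d\beta_c}=1-s-\frac43s^2-\frac{13}3s^3-\frac{979}{45}s^4-\frac{2009}{15}s^5+O(s^6),$$
and Theorem 1 supplies the error bound.

Theorem 1 follows from a more precise statement. Let $\Pi_k(b,s)=\sum_{j<k}P_j(b)s^j$.

**Theorem 2.** *For $N\ge1$ and $k\ge2$ there are $C,c>0$ such that the following hold for all large $d$ and all $0\le b\le1+2s$.*

1. *If $\Pi_k\ge Cs^k$, then $b$ is disordered, and $|1/\chi_L(b)-\Pi_k|\le Cs^k$ for all large $L$.*
2. *If $\Pi_k\le-Cs^k$, then $\liminf_L\langle|\bar\sigma|^2\rangle_{b,0}\ge c|\Pi_k|$.*

We do not prove that $b_-=b_+$, and we make no claim about Borel summability.

### 1.4 Method

The starting point is the idea used by Mejía Miranda and Slade [MS] for lattice trees and animals. They expand the *one-point function* around a mean-field branching structure. Each coincidence among the branches costs a power of $1/d$, and long branches are controlled by a crude estimate that improves with their length.

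We apply this to a single spin. Iterating the single-site Gibbs equation (Callen's identity [C]) turns the spin into a signed branching walk, which we classify by its coincidences. A particle that has moved far enough becomes an average over a large block of spins. The outcome is an approximate equation of state with a linear coefficient $\lambda(b,s)$.

When $\lambda<0$, the infrared estimate of [MS, Lemma 5.1] and convexity give long-range order. A related use of the infrared bound, for low-temperature expansions, appears in [GO].

When $\lambda>0$, we need errors proportional to the magnetisation. We first prove, by a maximum principle, that block averages are small under every boundary condition. We then use Wolff's cluster representation [W, ES, CC] to turn this into an inequality of Simon's type [S2].

## 2. Conventions

Fix $k\ge2$ and set
$$n=16k,\qquad \ell=52k+1 .$$
Constants, including those in $O(\cdot)$, depend only on $N$ and $k$. Throughout, $d$ is large in terms of $N,k$, and $0\le b\le1+2s$ unless stated otherwise.

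For $x\in\mathbb Z^d$, $|x|$ is the $\ell^1$ norm, and $B_r=\{x:|x|\le r\}$. Let $D$ be the simple random walk kernel and $I$ the identity kernel. Juxtaposition of kernels denotes convolution. We write $F^{(x)}$ for the translate by $x$ of a function $F$ of the spins, and put
$$\phi_\Lambda=\frac1{|\Lambda|}\sum_{y\in\Lambda}\sigma_y,\qquad h_x=bs\sum_{y\sim x}\sigma_y .$$

For a monomial $P$ in $u^1,\dots,u^N$, let
$$f_P(h)=\frac{\int P(u)e^{h\cdot u}du}{\int e^{h\cdot u}du}.$$
The conditional expectation of $P(\sigma_x)$ given all other spins is $f_P(h_x+\eta_x)$. The function $f_P$ is smooth, has rational Taylor coefficients, and has the same parity as $P$ in each component.

The moments $\mu_j=\int(u^1)^{2j}du$ satisfy $\mu_{j+1}=\frac{N(2j+1)}{N+2j}\mu_j$. Hence $z(r)=\int e^{ru^1}du$ satisfies $z'(r)<rz(r)$ for $r>0$. The function $\varphi=z'/z$ is increasing, and
$$f_{u^\alpha}(h)=\varphi(|h|)\frac{h^\alpha}{|h|}=h^\alpha-\frac{|h|^2h^\alpha}{N+2}+O(|h|^5). \tag{3}$$
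It follows that $\varphi(r)\le r-cr^3$ on any fixed bounded interval of $[0,\infty)$.

## 3. The expansion

### 3.1 Free monomials

A *monomial* is a formal product $\nu=\prod_{i=1}^q\sigma_{y_i}^{\alpha_i}$, of degree $q\ge0$. We regard $\mathbb Z^d\subset\mathbb Z^{d+1}$, so a fixed monomial makes sense for all large $d$. It is *simple* if the $y_i$ are distinct.

Let $\Gamma$ be the group of signed permutations of the $d$ lattice coordinates. Write $[\nu]=\mathbb E_g\,g\nu$, where $g$ is uniform in $\Gamma$. We use the same brackets for other functions of the spins.

A lattice coordinate is *private* to the $i$th factor if it is nonzero in $y_i$ and zero in $y_{i'}$ for all $i'\ne i$. A monomial is *$j$-free* if every factor has at least $j$ private coordinates. The empty monomial is $j$-free.

**Lemma 3.** *If $\nu$ is a fixed $j$-free monomial, $j\ge1$, there are sets $\Lambda_i\subset\Gamma y_i$ with $|\Lambda_i|\ge c_\nu d^j$ such that*
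$$[\nu]=\mathbb E_g\prod_i\phi^{\alpha_i}_{g\Lambda_i}.$$
*The sets depend only on the positions of the factors.*

*Proof.* Choose $j$ private coordinates for each factor. Enlarge each chosen coordinate to a set of order $d$ coordinates by adding coordinates unused by $\nu$, keeping these sets disjoint. Permute each set uniformly and independently. The positions $y_i$ then move independently, each uniformly over a set $\Lambda_i$ of the stated size. Now average over $\Gamma$. ∎

### 3.2 Updates

Let $t$ be a parameter. To *update* a monomial $\nu$ at one of its sites $x$, write $\nu=P(\sigma_x)\nu'$, where $\nu'$ has no factor at $x$. Let $f_P^{<}$ be the Taylor polynomial of $f_P$ of degree $\ell-1$. Then
$$[\nu]=\big[(P(\sigma_x)-f_P(h_x+t\mathbf e))\nu'\big]+\big[(f_P-f_P^<)(h_x+t\mathbf e)\nu'\big]+\big[f_P^<(h_x+t\mathbf e)\nu'\big]. \tag{4}$$
We call the first term a *null term*.

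The last term is a rational linear combination of expressions
$$t^ab^js^j\sum_{e_{(1)},\dots,e_{(j)}}\big[\nu'\sigma^{\alpha_1}_{x+e_{(1)}}\cdots\sigma^{\alpha_j}_{x+e_{(j)}}\big],$$
where each step $e_{(i)}$ ranges over the $2d$ unit vectors.

Suppose that the positions in $\nu$ use $r$ coordinates, and call the other coordinates *new*. Group the $j$-tuples of steps into orbits under signed permutations of the new coordinates. The summand is constant on each orbit. If the tuples in an orbit use $i$ distinct new coordinates, then $s^j$ times the size of the orbit equals
$$s^{j-i}\prod_{m=0}^{i-1}\big(1-2(r+m)s\big). \tag{5}$$

Choose one representative of each orbit, independently of $d$. The resulting monomials are the *children* of $\nu$. We call $j-i$ the *defect* of a child, and $j-i+a$ its *cost*.

For each expression above, exactly one orbit has defect zero. In it, the new factors step in distinct new coordinates. Each of them therefore has a private coordinate, and the factors of $\nu'$ keep theirs.

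Starting from a fixed monomial, update repeatedly. Stop a branch as soon as one of the following holds:

* its total cost is at least $\ell$;
* its monomial is $1$-free and has degree at least $\ell$;
* its monomial is $n$-free.

Otherwise update at the site of a factor with the fewest private coordinates, breaking ties independently of $d$.

**Lemma 4.** *This procedure terminates. For all large $d$ it gives a pointwise identity*
$$[\nu]=T_t+R_t+Z_t .$$
*Each of the three parts is a finite linear combination, with terms and coefficients in $\mathbb Q[b,s,t]$ chosen independently of $d$. The part $T_t$ consists of symmetrised $n$-free monomials, $Z_t$ consists of null terms, and $R_t$ consists of terms of three types:*

* *(R1) $[(f_P-f_P^<)(h_x+t\mathbf e)\nu']$;*
* *(R2) $[\nu']$, with $\nu'$ $1$-free and of degree at least $\ell$;*
* *(R3) $s^it^{\ell-i}[\nu']$, with $0\le i\le\ell$.*

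*At $t=0$, every surviving term has the same parity as $\nu$ in each spin component.*

*Proof.* Each monomial has finitely many children. An infinite branch would eventually use only steps of cost zero, so it suffices to exclude an infinite run of such steps.

While some factor has no private coordinate, a step of cost zero reduces the number of such factors. Once the monomial is $1$-free, it stays $1$-free, and each updated site carries a single factor. By (3), a step of cost zero then either raises the degree, or moves that factor and gives it one more private coordinate. The degree can rise only finitely often before the branch stops. Between rises, at most $n\ell$ moves make the monomial $n$-free. So the tree is finite.

The remaining assertions follow from (4), (5) and the parity of $f_P$. ∎

We expand only the spin $\sigma_0^1$ and the monomials $\sigma_0^\alpha\sigma_{e_1}^\alpha$, where $e_1$ is the first lattice unit vector. For $\sigma_0^1$ we make one change: the term $h_0^1$ produced by the first update is placed in $T_t$ and not expanded further.

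Fix $w$, independent of $d$, such that all sites occurring in these expansions lie in $B_w$. Call $\Lambda\subset B_w$ a *block* if $|\Lambda|\ge c_0d$, and a *large block* if $|\Lambda|\ge c_0d^n$. Here $c_0\in(0,1]$ is small enough that Lemma 3 gives blocks for the terms (R2) and large blocks for the $n$-free terms.

### 3.3 The expansion of a spin

Unless stated otherwise, $T_t,R_t,Z_t$ now refer to $\sigma_0^1$.

**Proposition 5.** *We have $\sigma_0^1-T_0=(A\sigma^1)(0)-\mathcal N$, with the following properties.*

*(a) The kernel $A$ is $\Gamma$-invariant, and*
$$A=I-bD-sV,\qquad |V|\le C\sum_{j\le w}D^j\ \text{ pointwise}.$$
*Its total mass $\lambda(b,s)=\sum_yA(y)$ lies in $\mathbb Q[b,s]$, and $\lambda(b,0)=1-b$.*

*(b) The nonlinear part is*
$$\mathcal N=-\frac{b^{3n}}{N+2}\big[\sigma^1_{y_1}(\sigma_{y_2}\cdot\sigma_{y_3})\big]+s\mathcal N_3+\mathcal N_5 .$$
*Each $y_i$ is a sum of $n$ unit vectors, and the $3n$ coordinates involved are distinct. The terms $\mathcal N_3$ and $\mathcal N_5$ are $\mathbb Q[b,s]$-combinations of symmetrised $n$-free monomials, of degree $3$ and of degree at least $5$ respectively.*

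*(c) The coefficient of the empty monomial in $T_t$ is $\gamma t+O(t^2)$, where $\gamma\in\mathbb Q[b,s]$ and $\gamma(b,0)=1$.*

*Proof.* By parity, every monomial in $T_0$ has odd degree, and those of degree one have the form $\sigma_y^1$.

By (3), the first update produces $h_0^1+t$ and terms of order at least three in $(h_0,t)$. When $s$ is set to $0$ in the coefficients, only branches of total defect zero remain. Along these branches the monomials are simple, and the degree plus the accumulated power of $t$ never decreases. This proves (c).

At $s=t=0$, the only branches that end in degree three start with the cubic term of (3) and then move each of the three factors $n-1$ times. This proves (b).

For (a), define $\operatorname{ex}(y)$ to be $|y|$ minus the number of nonzero coordinates of $y$. Let $\operatorname{ex}(\nu)$ be the maximum of $\operatorname{ex}$ over the sites of $\nu$, with value zero for the empty monomial. Call $\nu$ *good* if it is simple and has degree at least three. Put
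$$\Phi(\nu)=\operatorname{ex}(\nu)+\mathbf 1\{\nu\text{ is not good}\}.$$
We claim that, on branches carrying no power of $t$, $\Phi$ is at most the total defect from the first update onwards.

After the first update, $\operatorname{ex}=0$, and the monomial is good if the defect is zero. In each later update, $\operatorname{ex}$ increases by at most one. There are three cases.

* *Defect zero.* Then $\operatorname{ex}$ does not increase, and a good monomial stays good.
* *Defect at least two.* Then $\Phi$ increases by at most two.
* *Defect one.* Suppose that $\operatorname{ex}$ increases. Then one new factor has stepped along an old coordinate, to a site whose excess is greater than that of every occupied site. That site was therefore empty. All other new factors step in distinct new coordinates, so a good monomial stays good. Thus the two terms of $\Phi$ cannot both increase.

This proves the claim. Since $\sigma_y^1$ is not good, its coefficient in $T_0-h_0^1$ is divisible by $s^{\operatorname{ex}(y)+1}$.

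Finally, $[\sigma_y^1]$ is the average of $\sigma^1$ over $\Gamma y$, and $|\Gamma y|\ge cd^{\,|y|-\operatorname{ex}(y)}$. For $z\in\Gamma y$ we therefore have
$$\frac{s^{\operatorname{ex}(y)}}{|\Gamma y|}\le Cs^{|y|}\le CD^{|y|}(z).$$
This proves (a). ∎

The kernel $I-A$ need not be nonnegative. The next lemma repairs this. Define the probability kernel
$$W=\sum_{j\ge0}2^{-j-1}D^j\quad\text{if }b\ge\tfrac34,\qquad W=I\quad\text{if }b<\tfrac34,$$
and put $K=I-WA$.

**Lemma 6.** *If $b<\frac34$, then $\|K\|_1\le\frac45$. If $b\ge\frac34$, then $K\ge W/3$ pointwise and $\|K\|_1=1-\lambda$.*

*Proof.* In the first case $K=bD+sV$. In the second case $WD=2W-I$, so
$$K=(1-b)I+(2b-1)W+sWV .$$
We have $I\le2W$ and $WD^j\le2^jW$. Proposition 5(a) gives $|WV|\le CW$. Since $b\le1+2s$, it follows that $K\ge(\frac12-Cs)W$. The total mass of $K$ is $1-\lambda$. ∎

## 4. Block averages under arbitrary boundary conditions

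Let $\mathcal G(r,\tau)$ be the class of probability measures on $S^{B_{r+1}}$ with the following property: given the spins outside $B_r$, the spins in $B_r$ have the Gibbs law in some deterministic field with $|\eta_x|\le\tau$. Put
$$M(r,\tau)=\sup_{\mathcal G(r,\tau)}|\langle\sigma_0\rangle| .$$

By the Markov property, $M$ is nonincreasing in $r$. It is nondecreasing in $\tau$. Likewise, a measure in $\mathcal G(r+r',\tau)$ satisfies $|\langle\sigma_x\rangle|\le M(r,\tau)$ for all $x\in B_{r'}$.

Bounds proved for $\mathcal G(r,\tau)$ apply on a large torus with fields bounded by $\tau$. They continue to apply after conditioning on the spins outside $B_r$.

**Lemma 7.** *Let $\Lambda\subset B_{r'}$ and $0<\theta,\delta\le1$. Every measure in $\mathcal G(r+r',\tau)$ satisfies*
$$\mathbb P\big(|\phi_\Lambda|>M(r,\tau+\theta)+2\delta\big)\le C\delta^{-N}e^{-\theta\delta|\Lambda|}.$$

*Proof.* Let $v$ be a unit vector and write $M=M(r,\tau+\theta)$. For $0\le\theta'\le\theta$, tilting by $\exp(\theta'|\Lambda|\,v\cdot\phi_\Lambda)$ gives a measure in $\mathcal G(r+r',\tau+\theta)$. Hence
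$$\frac{d}{d\theta'}\log\big\langle e^{\theta'|\Lambda|v\cdot\phi_\Lambda}\big\rangle\le|\Lambda|M .$$
Integration and Markov's inequality give $\mathbb P(v\cdot\phi_\Lambda>M+\delta)\le e^{-\theta\delta|\Lambda|}$. Take a union bound over a $\delta/\sqrt N$-net of unit vectors. ∎

**Lemma 8.** *Let $r_1=\lceil d^{1/3}\rceil$. Then $M(r_1,s^{1/2})\le Cs^{1/12}$. Moreover, for every block $\Lambda$ and every measure in $\mathcal G(r_1,s^{1/2})$,*
$$\mathbb P(|\phi_\Lambda|>s^{1/13})\le e^{-d^{2/5}}. \tag{6}$$

*Proof.* Put $\delta=s^{1/4}$, $\theta=\delta^2$ and $i_*=\lceil1/\delta\rceil$. The numbers
$$M_i=M\big(i+1,(i_*+2-i)\theta\big),\qquad 0\le i\le i_*,$$
are nonincreasing and lie in $[0,\sqrt N]$. So some $i<i_*$ satisfies $M_{i+1}\ge M_i-C\delta$.

Take a measure in the class defining $M_{i+1}$, and apply Lemma 7 to the set of neighbours of $0$. Since $|\eta_0|\le C\delta$ and $b\le1+2s$, we get $|h_0+\eta_0|\le M_i+C\delta$ outside an event of probability at most $C\delta^{-N}e^{-1/\delta}$. By (3),
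$$M_i-C\delta\le M_{i+1}\le\varphi(M_i)+C\delta\le M_i-cM_i^3+C\delta .$$
Thus $M(i_*+1,2s^{1/2})=M_{i_*}\le M_i\le Cs^{1/12}$.

Since $r_1\ge i_*+1+w$, the first assertion follows. For (6), apply Lemma 7 with $\theta=\tau=s^{1/2}$ and $\delta=s^{1/12}$. The exponent $\theta\delta|\Lambda|$ is then at least $cd^{5/12}$. ∎

We record two consequences. For $0\le t\le s$ and any measure in $\mathcal G(r_1,s^{1/2})$, each of our expansions satisfies
$$\big\langle|R_t|+|\partial_tR_t|\big\rangle\le Cs^{4k},\qquad |\langle Z_t\rangle|\le C\max_{y\in B_w}|\eta_y-t\mathbf e|. \tag{7}$$
For the first bound, apply Taylor's theorem to (R1) and Lemma 3 to (R2), and then use (6) and $(\ell-1)/13=4k$. The terms (R3) are immediate. The second bound follows by conditioning on all spins except the updated one.

**Proposition 9.** *Suppose that $\lambda(b,s)\ge0$, and let $r_2=2d(s^{-4k}+2)$. For every large block $\Lambda$ and every measure in $\mathcal G(r_2,s^{8k})$,*
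$$\mathbb P(|\phi_\Lambda|>2s^k)\le e^{-d^3}. \tag{8}$$

*Proof.* Put $\delta=s^{4k}$, $\theta=\delta^2$ and $i_*=1/\delta$, and define
$$M_i=M\big(2d(i+1),(i_*+2-i)\theta\big),\qquad0\le i\le i_* .$$
For a large block, $\theta\delta|\Lambda|\ge cd^{4k}$, so the bound in Lemma 7 is at most $e^{-d^3}$. It therefore suffices to prove $M_{i_*}\le s^k$.

Choose $i<i_*$ with $M_{i+1}\ge M_i-C\delta$, and write $M=M_i$. Suppose, for a contradiction, that $M>s^k$. Then $\delta\le M^4$, and Lemma 8 gives $M\le Cs^{1/12}$.

*Step 1: the equation near a maximum.* By rotation invariance, the class defining $M_{i+1}$ contains a measure with $\langle\sigma_0^1\rangle\ge M-C\delta$. Its field is bounded by $3\delta$. Set $m_x=\langle\sigma_x^1\rangle$ for $x\in B_{2d}$, and $m_x=M$ elsewhere. Then $|m_x|\le M$ for all $x$.

For $|x|\le d$, Proposition 5 and (7) give
$$(Am)(x)=\langle\mathcal N^{(x)}\rangle+O(\delta).$$
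The mass of $W$ outside $B_d$ is at most $2^{-d}$. Hence
$$m_0-(Km)(0)=X+O(\delta),\qquad X:=\sum_{|x|\le d}W(x)\langle\mathcal N^{(x)}\rangle . \tag{9}$$
By Lemma 7, for every $|x|\le d$ and every large block $\Lambda$,
$$\mathbb P(|\phi_{x+\Lambda}|>M+2\delta)\le e^{-d^3}. \tag{10}$$
With Lemma 3, this shows that each term of degree $j$ in $\mathcal N^{(x)}$ has expectation $O(M^j)$. In particular, $X=O(M^3)$.

If $b<\frac34$, then (9) and Lemma 6 give $M/5\le CM^3$, which is impossible. So assume $b\ge\frac34$, and put
$$U=\sum_yW(y)(M-m_y)\ge0 .$$
Since $\lambda\ge0$, Lemma 6 gives $(Km)(0)\le M-U/3$. Thus (9) yields
$$0\le U/3\le X+C\delta , \tag{11}$$
and so $U\le CM^3$.

*Step 2: the sign of the cubic term.* Let $\Lambda_1,\Lambda_2,\Lambda_3$ be the large blocks that Lemma 3 assigns to $y_1,y_2,y_3$. Write $\phi_j=\phi_{x+g\Lambda_j}$. By (10),
$$\langle|\phi_j-M\mathbf e|^2\rangle\le2M\big(M-\langle\phi_j^1\rangle\big)+C\delta .$$
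Averaging $M-\langle\phi_j^1\rangle$ over $g$ gives the average of $M-m$ over $x+\Gamma y_j$. The uniform measure on $\Gamma y_j$ is at most $CD^n$, and $WD^n\le2^nW$. Therefore
$$\sum_{|x|\le d}W(x)\,\mathbb E_g\langle|\phi_j-M\mathbf e|^2\rangle\le CMU+C\delta\le CM^4 . \tag{12}$$

When all three $|\phi_j|$ are at most $2M$, we have
$$|\phi_1^1(\phi_2\cdot\phi_3)-M^3|\le CM^2\sum_j|\phi_j-M\mathbf e| .$$
Now (10), (12), the Cauchy–Schwarz inequality and Proposition 5(b) give
$$X=-\frac{b^{3n}}{N+2}M^3+O(M^4+sM^3)\le-cM^3 .$$
This contradicts (11), because $\delta\le M^4$. ∎

## 5. The disordered side

Assume throughout this section that $\lambda(b,s)\ge s^k$. We work on a torus with $L>2r_2+4$, in a field $\eta_x=t_x\mathbf e$ with $0\le t_x\le s^{8k}$. Write $m_x=\langle\sigma_x^1\rangle$. Let $\rho$ be the map that negates the first component of every spin.

Add a ghost vertex. Given $\sigma$, open edges independently as follows:

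* the edge $xy$, with probability $1-e^{-2\beta(\sigma_x^1\sigma_y^1)_+}$;
* the edge from $x$ to the ghost, with probability $1-e^{-2t_x(\sigma_x^1)_+}$.

Let $\mathcal C$ be the set of sites connected to the ghost. Note that $\sigma^1>0$ on $\mathcal C$. Let $\sigma'$ be obtained from $\sigma$ by negating $\sigma_x^1$ for all $x\notin\mathcal C$.

In the joint law, the first components contribute the weight $e^{-\beta|\sigma_x^1\sigma_y^1|}$ for a closed edge and $2\sinh(\beta(\sigma_x^1\sigma_y^1)_+)$ for an open edge. Ghost edges have analogous weights. So replacing $\sigma$ by $\sigma'$, with the edges unchanged, preserves the joint law. In particular,
$$m_x=\mathbb E[\sigma_x^1\mathbf 1_{x\in\mathcal C}]\ge0 .$$

**Lemma 10.** *We have $\mathbb P(x\in\mathcal C)\le Cm_x$ and $t_x\le Cm_x$.*

*Proof.* Condition on all spins except $\sigma_x$ and on all edges not incident to $x$. Put
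$$a=t_x+\beta\sum_y\sigma_y^1,$$
where the sum is over the neighbours $y$ of $x$ that are connected to the ghost without using $x$. Then $t_x\le a\le C$.

The conditional density of $\sigma_x$ lies between two positive constants. Given also $\sigma_x$, the probability that $x\in\mathcal C$ is $1-e^{-2a(\sigma_x^1)_+}$. Hence the conditional expectations of both $\mathbf 1_{x\in\mathcal C}$ and $\sigma_x^1\mathbf 1_{x\in\mathcal C}$ lie between $ca$ and $Ca$. Taking expectations proves both claims. ∎

**Lemma 11.** *For every $x$,*
$$|\langle(\mathcal N+R_0)^{(x)}\rangle|\le Cs^{2k}\max_{|y-x|\le r_2+1}m_y .$$

*Proof.* Take $x=0$. Write out the averages over $\Gamma$, using Lemma 3 for $\mathcal N$ and for (R2). It suffices to bound $\langle F\rangle$ for each resulting function $F$. Each such $F$ is bounded, depends only on the spins in $B_w$, and is odd under $\rho$.

To each $F$ we attach a $\rho$-invariant event $\mathcal E$ and a radius $r$:

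| $F$ | $\mathcal E$ | $r$ |
|---|---|---|
| product of at least three components of large-block averages | all these averages have norm at most $2s^k$ | $r_2$ |
| (R1) or (R2) | the block averages involved have norm at most $s^{1/13}$ | $r_1$ |
| (R3) | the whole space | $r_1$ |

For (R1), the block is the set of neighbours of the updated site.

By telescoping products, and by Taylor's theorem for (R1), there is a probability measure $\pi$ on $B_w$ such that
$$|F(\sigma)-F(\tilde\sigma)|\le Cs^{2k}\,\pi\{y:\sigma_y\ne\tilde\sigma_y\}\qquad\text{for all }\sigma,\tilde\sigma\in\mathcal E. \tag{13}$$

Let $\zeta$ be the supremum of the conditional probability of $\mathcal E^c$ given the spins outside $B_r$. We have
$$|B_{r_1+1}|\le(2d+1)^{r_1+1}=e^{O(d^{1/3}\log d)},\qquad |B_{r_2+1}|\le(2r_2+3)^d=e^{O(d\log d)}.$$
So (6) and (8) give, in every case,
$$\zeta|B_{r+1}|\le s^{2k}. \tag{14}$$

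Take $\tilde\sigma=\rho\sigma'$. It differs from $\sigma$ exactly on $\mathcal C$, and $2\langle F\rangle=\mathbb E[F(\sigma)-F(\tilde\sigma)]$. By (13), the $\rho$-invariance of $\mathcal E$ and the invariance of the joint law,
$$|\langle F\rangle|\le Cs^{2k}\sum_y\pi(y)\mathbb P(y\in\mathcal C)+C\,\mathbb P(\sigma\notin\mathcal E,\ \mathcal C\cap B_w\ne\emptyset). \tag{15}$$

If $\mathcal C$ meets $B_w$, then one of the following occurs.

* Some $y\in B_r$ has an open ghost edge. Given $\sigma$, this has probability at most $Ct_y$ for each $y$.
* Some $y$ with $|y|=r+1$ is connected to the ghost by a path avoiding $B_r$. Given the spins outside $B_r$, this event is independent of $\mathcal E$.

The last probability in (15) is therefore at most
$$C\zeta\sum_{y\in B_r}t_y+\zeta\sum_{|y|=r+1}\mathbb P(y\in\mathcal C).$$
Lemma 10 and (14) complete the proof. ∎

**Proposition 12.** *If $\lambda(b,s)\ge s^k$, then $b$ is disordered. Moreover, for $L>2r_2+4$,*
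$$1/\chi_L(b)=\lambda/\gamma+O(s^k). \tag{16}$$

*Proof.* Proposition 5, (7) and Lemma 11 give
$$|(Am)(x)|\le Cs^{2k}\max_{|y-x|\le r_2+1}m_y+C\max_{|y-x|\le w}t_y .$$
Also $m=Km+WAm$, and $\|K\|_1\le1-s^k$ by Lemma 6.

Put $\|m\|_\omega=\max_xe^{\omega|x|}|m_x|$, using the torus distance. The kernels $K$ and $W$ have exponential tails, and $Cs^{2k}\le s^k/4$. By continuity in $\omega$, there is $\omega_0>0$, independent of $L$ and of the field, such that
$$\|m\|_\omega\le(1-s^k/2)\|m\|_\omega+C\|t\|_\omega\qquad(0\le\omega\le\omega_0).$$
Hence $\|m\|_\omega\le Cs^{-k}\|t\|_\omega$.

For a constant field $t$, the case $\omega=0$ gives $\partial_tp_L\le Cs^{-k}t$. So the spontaneous magnetisation vanishes. For the field $t_x=t\mathbf 1_{x=0}$, divide by $t$ and let $t\downarrow0$. This gives
$$0\le\langle\sigma_0^1\sigma_x^1\rangle_{b,0}\le Cs^{-k}e^{-\omega_0|x|}.$$
Thus $b$ is disordered.

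For (16), fix $L$ and take a constant field $t\downarrow0$. Since $\langle Z_t\rangle_{b,t}=0$,
$$\langle\sigma_0^1-T_0-R_0\rangle_{b,t}=t\,\big\langle\partial_t(T_t+R_t)|_{t=0}\big\rangle_{b,0}+o(t).$$
By Lemma 11, the left side equals $(\lambda+O(s^{2k}))m_0$. By Lemma 3 and (8), each nonempty $n$-free monomial in $T_t$ has expectation $O(s^k)$. With (7), the right side therefore equals $t(\gamma+O(s^k))+o(t)$. Since $m_0/t\to\chi_L$ and $\gamma=1+O(s)$, (16) follows. ∎

## 6. The ordered side

We use the infrared bound [FSS], which holds for any compactly supported single-spin measure and hence in a constant field. For all $b>0$, all $t$ and every nonzero torus frequency $\xi$, it states that
$$\sum_x\langle\sigma_0\cdot\sigma_x\rangle_{b,t}\,e^{i\xi\cdot x}\le\frac{N}{b(1-\hat D(\xi))}. \tag{17}$$
We also use the following bounds for normalised integrals over $[-\pi,\pi]^d$, valid uniformly in $d\ge5$ [MS, §5]:
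$$\int(1-\hat D)^{-2}\le C,\qquad\int\hat D^{2j}\le C_js^j .$$

Write $(1-\hat D)^{-1}=1+\hat D+\hat D^2+\hat D^3+\hat D^4/(1-\hat D)$. The Cauchy–Schwarz inequality then gives $\int(1-\hat D)^{-1}=1+s+O(s^2)$. By (17) and Parseval's identity,
$$\liminf_L\langle|\bar\sigma|^2\rangle_{b,0}\ge N-\frac Nb\int(1-\hat D)^{-1}.$$
This is the classical argument of [FSS], and it shows that
$$\text{every }b\ge1+2s\text{ is ordered.} \tag{18}$$

Now let $\frac12\le b\le1+2s$. Let $\Lambda$ be a large block and $\pi$ the uniform measure on it. Then $L^{-d}\sum_\xi|\hat\pi(\xi)|^4\le1/|\Lambda|$. For large $L$, (17) and the Cauchy–Schwarz inequality give
$$\langle|\phi_\Lambda-\bar\sigma|^2\rangle_{b,t}\le\frac{C}{L^d}\sum_{\xi\ne0}\frac{|\hat\pi(\xi)|^2}{1-\hat D(\xi)}\le C|\Lambda|^{-1/2}\le Cs^{8k}.$$
By Lemma 3, each $n$-free monomial $\nu=\prod_i\sigma_{y_i}^{\alpha_i}$ in our expansions therefore satisfies
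$$\langle[\nu]\rangle_{b,t}=\Big\langle\prod_i\bar\sigma^{\alpha_i}\Big\rangle_{b,t}+O(s^{4k}). \tag{19}$$

**Proposition 13.** *If $\lambda(b,s)=-\epsilon\le-s^k$, then $\liminf_L\langle|\bar\sigma|^2\rangle_{b,0}\ge c\epsilon$.*

*Proof.* The hypothesis forces $b=1+O(s)$. Put $b'=b-s^{3k/2}$, so that $\lambda(b',s)\le-\epsilon/2$.

*Step 1: the magnetisation in a small field.* The function $p(b',\cdot)$ is even and convex. Choose $t\in[s^{3k},2s^{3k}]$ at which it is differentiable, and let $m\ge0$ be its derivative there.

For $v\in\mathbb R^N$, rotation invariance gives
$$L^{-d}\log\big\langle e^{L^dv\cdot\bar\sigma}\big\rangle_{b',t}\longrightarrow p(b',|t\mathbf e+v|)-p(b',t).$$
The limit is differentiable at $v=0$, with gradient $m\mathbf e$. By the exponential Markov inequality, $\bar\sigma\to m\mathbf e$ in probability. Lemma 8 gives $m\le Cs^{1/12}$.

Take expectations in $\sigma_0^1=T_t+R_t+Z_t$ and let $L\to\infty$. Proposition 5, (7) and (19) give
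$$\lambda(b',s)\,m=\gamma(b',s)\,t+O(m^3+tm+t^2+s^{4k}).$$
Thus $\epsilon m/2+t/2\le Cm^3$. This forces $m>0$, and then
$$m^2\ge c\epsilon. \tag{20}$$

*Step 2: removing the field.* The energy is
$$\mathcal H_L(b,t)=\langle\sigma_0\cdot\sigma_{e_1}\rangle_{b,t}=2\partial_bp_L(b,t).$$
Apply Lemma 4 to each monomial $\sigma_0^\alpha\sigma_{e_1}^\alpha$. At $t=0$, all the resulting $n$-free monomials have even degree. At $s=t=0$, exactly one branch ends in degree two. It keeps both components equal to $\alpha$, and its coefficient is a power of $b$.

By (7) and (19), there is therefore a polynomial $E$ such that, for $b''\in\{b,b'\}$, $0\le t''\le2s^{3k}$ and large $L$,
$$\mathcal H_L(b'',t'')=E(b'',s)+(1+O(s))\langle|\bar\sigma|^2\rangle_{b'',t''}+O\big(\langle|\bar\sigma|^4\rangle_{b'',t''}+s^{3k}\big). \tag{21}$$

The function $p_L$ is convex in $b$ and $\sqrt N$-Lipschitz in $t$. Hence
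$$\mathcal H_L(b,0)\ge2\,\frac{p_L(b,0)-p_L(b',0)}{b-b'}\ge\mathcal H_L(b',t)-\frac{4\sqrt N\,t}{b-b'} .$$
Insert (21) at both ends, and use $|\bar\sigma|^2\le N$ and $|E(b,s)-E(b',s)|\le Cs^{3k/2}$. We obtain
$$C\liminf_L\langle|\bar\sigma|^2\rangle_{b,0}\ge m^2/2-Cs^{3k/2}.$$
By (20) and $\epsilon\ge s^k$, the right side is at least $c\epsilon$. ∎

## 7. Identification of the series

### 7.1 The formal series

We recall the star-graph expansion [DH, BP], which justifies (1).

For a finite graph $H$ in zero field and for small $\beta$, put $G_H(x,y)=\langle\sigma_x^1\sigma_y^1\rangle_H$ and
$$\Psi(H)=\sum_{x,y}G_H^{-1}(x,y)-|V(H)| .$$
Isolated vertices contribute nothing, and $\Psi$ is additive over disjoint unions.

Suppose that $H=H_1\cup H_2$, where the two graphs share exactly one vertex $z$. By $O(N)$ invariance, $G_H$ restricts to $G_{H_i}$ on $H_i$, and $G_H(x,y)=G_H(x,z)G_H(z,y)$ for $x\in H_1$ and $y\in H_2$. Since $G_H(z,z)=1$, it follows that $G_H^{-1}=G_{H_1}^{-1}+G_{H_2}^{-1}-\mathbf 1_{(z,z)}$, with matrices extended by zero. So $\Psi$ is additive in this case too.

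Define $\psi(H)=\sum_{H'\subset H}(-1)^{|H\setminus H'|}\Psi(H')$, summing over subsets of the edges. By additivity, $\psi(H)$ vanishes unless $H$ is a single edge or is $2$-connected. Also $\psi(H)=O(\beta^{|H|})$, where $|H|$ is the number of edges. Indeed, if each edge has its own coupling, then $\psi(H)$ vanishes when any one coupling does.

Since $\Psi(\mathbb T_L)=L^d(1/\chi_L-1)$, the Taylor series of $1/\chi_L$ stabilises to
$$1+\sum_H\psi(H),$$
summed over translation classes of finite subgraphs of $\mathbb Z^d$.

A $2$-connected subgraph with $i$ edges uses each of its directions at least twice, so it spans $j\le i/2$ directions. The set of directions can be chosen in $\binom dj$ ways. Hence, for $i\ge2$, the coefficient of $b^i$ is a rational polynomial in $s$ divisible by $s^{\lceil i/2\rceil}$. This gives (1), with $P_0=1-b$ and $\deg P_j\le2j$ for $j\ge1$.

### 7.2 The first coefficients

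Only edges, $4$-cycles and $6$-cycles contribute to $P_1,P_2,P_3$. The numbers of their translation classes are $d$, $\binom d2$ and $16\binom d3+2\binom d2$.

For a single edge, the correlation is $v=\varphi(\beta\sqrt N)/\sqrt N=\beta-\kappa\beta^3+O(\beta^5)$, and $\psi=-2v/(1+v)$.

For a cycle of length $i$, diagonalise the kernel $e^{\beta u\cdot u'}$ in spherical harmonics. Its normalised eigenvalues are $v_0=1$, $v_1=v$, $v_2=\kappa v^2+O(v^4)$, and $v_l=O(v^l)$ in general. (For $N=1$, only degrees $0$ and $1$ occur.) Multiplication by $u^1$ links only adjacent degrees. Its squared Hilbert–Schmidt norm is $1$ from degree $0$ to degree $1$, and $N-1$ from degree $1$ to degree $2$. So for $0<r<i$,
$$G(0,r)=\frac{v^r+v^{i-r}+(N-1)(v_2^rv^{i-r}+v^rv_2^{i-r})}{1+Nv^i}+O(v^{2i}).$$
Using $(N-1)\kappa-N=-3\kappa$, we find that the susceptibility of the cycle is
$$\chi=\frac{1+v}{1-v}-2v^i-(2+6\kappa)v^{i+1}+O(v^{i+2}).$$
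Therefore
$$\psi=i\Big(\frac1\chi-\frac{1-v}{1+v}\Big)=2i\,v^i\big(1-3(1-\kappa)v+O(v^2)\big).$$
Collecting powers of $s$ gives
$$P_1=b^2,\qquad P_2=b^4-(1-\kappa)b^3,\qquad P_3=4b^6-3(1-\kappa)b^5-(1+2\kappa)b^4 .$$
The formal root of (1) thus begins with
$$a_0=a_1=1,\qquad a_2=2+\kappa,\qquad a_3=6(1+\kappa). \tag{22}$$

### 7.3 Proof of Theorem 2

For each $k$ we have constructed polynomials $\lambda$ and $\gamma$ with $\gamma(b,0)=1$. Hence
$$\lambda/\gamma=\sum_{j<k}Q_j(b)s^j+O(s^k),\qquad Q_j\in\mathbb Q[b].$$
By (16), this also equals $1/\chi_L(b)+O(s^k)$ for $0\le b\le\frac12$ and large $L$. Comparing two values of $k$ shows that $Q_j$ does not depend on $k>j$. We claim that $Q_j=P_j$.

First, there are $b_0\in(0,\frac12]$ and $C$, depending only on $N$, such that $1/\chi_L$ is analytic and bounded by $C$ in the complex disc $|b|\le b_0$. This is the standard high-temperature cluster expansion. Expand $\prod_{xy}(1+(e^{\beta\sigma_x\cdot\sigma_y}-1))$ in a small complex constant field $t$. A connected set of $i$ edges has activity at most $(C|b|s)^i$ in modulus, and at most $(Cd)^i$ such sets contain a given site. The Kotecký–Preiss criterion [KP] makes $p_L$ analytic and bounded near $(0,0)$, uniformly in $d$ and $L$. Cauchy's estimate bounds $\chi_L=\partial_t^2p_L(b,0)$. Since $\chi_L(0)=1$, the assertion follows after shrinking the disc.

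Now put $g(b)=1/\chi_L(b)-\sum_{j<k}Q_j(b)s^j$, with $L$ large. This function is $O(s^k)$ on $[0,b_0]$, and each of its derivatives is bounded on $[0,b_0/2]$, uniformly in $d$ and $L$. For fixed $i$, an $i$th finite difference with step $s^{k/(i+1)}$ gives
$$|g^{(i)}(0)|\le C_{i}\,s^{k/(i+1)}.$$
So $P_j$ and $Q_j$ have the same coefficient of $b^i$ whenever $j<k/(i+1)$. Since $k$ is arbitrary, $P_j=Q_j$.

We have shown that $\lambda/\gamma=\Pi_k+O(s^k)$, where $\gamma=1+O(s)$. Theorem 2 now follows from Propositions 12 and 13. ∎

### 7.4 Proof of Theorem 1

We may assume $k\ge2$. On $[0,2]$ we have $\partial_b\Pi_k=-1+O(s)$. By the implicit function theorem, $\Pi_k(\cdot,s)$ has a unique root $b_k$ in this interval, and
$$b_k=\sum_{j<k}a_js^j+O(s^k)=1+s+O(s^2).$$
By Theorem 2, every $b\in[0,b_k-Cs^k]$ is disordered. By Theorem 2 and (18), every $b\ge b_k+Cs^k$ is ordered. Hence
$$b_k-Cs^k\le b_-\le b_+\le b_k+Cs^k .$$
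Formula (2) follows from (22). ∎

## References

[AS] M. Aizenman, B. Simon, Local Ward identities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).

[BC] M. Biskup, L. Chayes, Rigorous analysis of discontinuous phase transitions via mean-field bounds, *Comm. Math. Phys.* 238 (2003).

[BFS] D. Brydges, J. Fröhlich, T. Spencer, The random walk representation of classical spin systems and correlation inequalities, *Comm. Math. Phys.* 83 (1982).

[BP] P. Butera, M. Pernici, High-temperature expansions of the higher susceptibilities for the Ising model in general dimension d, *Phys. Rev. E* 86 (2012), 011139; arXiv:1209.3592.

[C] H. B. Callen, A note on Green functions and the Ising model, *Phys. Lett.* 4 (1963).

[CC] M. Campbell, L. Chayes, The isotropic O(3) model and the Wolff representation, *J. Phys. A* 31 (1998).

[DH] C. Domb, B. J. Hiley, On the method of Yvon in crystal statistics, *Proc. Roy. Soc. A* 268 (1962).

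[ES] R. G. Edwards, A. D. Sokal, Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm, *Phys. Rev. D* 38 (1988).

[F] M. E. Fisher, Critical temperatures of anisotropic Ising lattices. II. General upper bounds, *Phys. Rev.* 162 (1967).

[FG] M. E. Fisher, D. S. Gaunt, Ising model and self-avoiding walks on hypercubical lattices and "high-density" expansions, *Phys. Rev.* 133 (1964), A224.

[FSS] J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

[GF] P. R. Gerber, M. E. Fisher, Critical temperatures of classical n-vector models on hypercubic lattices, *Phys. Rev. B* 10 (1974).

[GO] A. Giuliani, S. Ott, Low temperature asymptotic expansion for classical O(N) vector models, arXiv:2302.07299.

[HS] T. Hara, G. Slade, The self-avoiding-walk and percolation critical points in high dimensions, *Combin. Probab. Comput.* 4 (1995).

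[HoS] R. van der Hofstad, G. Slade, Asymptotic expansions in $n^{-1}$ for percolation critical values on the $n$-cube and $\mathbb Z^n$, *Random Structures Algorithms* 27 (2005).

[KP] R. Kotecký, D. Preiss, Cluster expansion for abstract polymer models, *Comm. Math. Phys.* 103 (1986).

[MS] Y. Mejía Miranda, G. Slade, Expansion in high dimension for the growth constants of lattice trees and lattice animals, *Combin. Probab. Comput.* 22 (2013); arXiv:1208.3513.

[Q] Z. Qiu, Upper and lower bounds for the critical point of the three-dimensional Ising model, arXiv:2611.31872.

[S1] B. Simon, Mean field upper bound on the transition temperature in multicomponent ferromagnets, *J. Stat. Phys.* 22 (1980).

[S2] B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).

[W] U. Wolff, Collective Monte Carlo updating for spin systems, *Phys. Rev. Lett.* 62 (1989).
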